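\documentclass{article}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}

\theoremstyle{definition}
\newtheorem{defi}{Definition}
\theoremstyle{plain}
\newtheorem{thm}[defi]{Theorem}
\newtheorem{cor}[defi]{Corollary}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{mainlem}[defi]{Main Lemma}
\newtheorem{ques}[defi]{Question}
\newtheorem{obs}[defi]{Observation}
\newtheorem{fact}[defi]{Fact}

\newcommand{\forces}{\Vdash}
\newcommand{\re}{{\upharpoonright}}
\newcommand{\ka}{\kappa}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\M}{\mathcal{M}_\kappa}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\bb}{\mathfrak{b}_\kappa}
\newcommand{\dd}{\mathfrak{d}_\kappa}
\newcommand{\bt}{\mathfrak{b}_\kappa({\in^*})}
\newcommand{\dt}{\mathfrak{d}_\kappa({\in^*})}
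\newcommand{\bp}{\mathfrak{b}_\kappa(\mathsf{p}{\in^*})}
\newcommand{\dpp}{\mathfrak{d}_\kappa(\mathsf{p}{\in^*})}
\newcommand{\add}{\mathsf{add}}
\newcommand{\cov}{\mathsf{cov}}
\newcommand{\non}{\mathsf{non}}
\newcommand{\cof}{\mathsf{cof}}
\newcommand{\dom}{\mathrm{dom}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\cf}{\mathrm{cf}}
\newcommand{\hgt}{\mathrm{ht}}
\newcommand{\MS}{\mathrm{MS}}
\newcommand{\sub}{\subseteq}
\newcommand{\sem}{\setminus}
\newcommand{\ha}{{}^\frown}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Cicho\'n's diagram for inaccessible cardinals\\ has no further arrows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We show that, relative to a supercompact cardinal, no arrow can be added to the version of Cicho\'n's diagram for strongly inaccessible $\ka$ due to Brendle, Brooke-Taylor, Friedman and Montoya. In particular, each of $\bb<\non(\M)$, $\cov(\M)<\bb$ and $\dd<\non(\M)$ is consistent. Both inequalities in their generalization of the Bartoszy\'nski-Raisonnier-Stern Theorem can be strict, and for this an inaccessible cardinal suffices. Of the twelve assignments of $\ka^+$ and $\ka^{++}$ which the diagram permits, six were known to be consistent. We realize five more and leave one open.
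\end{abstract}

\section{Introduction}

Cicho\'n's diagram displays the order relations between the cardinal invariants of measure, category and eventual domination on the reals. It rests on two kinds of results: the ZFC-inequalities which give its arrows, and the forcing constructions which show that no arrow is missing (see~\cite{BJ95} for both).

Brendle, Brooke-Taylor, Friedman and Montoya~\cite{BBFM} carried the first kind over to the spaces $2^\ka$ and $\ka^\ka$ for strongly inaccessible $\ka$. Their central result is a version of the Bartoszy\'nski-Raisonnier-Stern Theorem, which bounds two invariants of the $\ka$-meager ideal by invariants of partial slaloms:
\[ \bp\le\add(\M) \qquad\text{and}\qquad \cof(\M)\le\dpp . \]
(Section 2 has the definitions and the resulting diagram.) They also obtained several independence results, and Shelah~\cite{Sh20} proved the consistency of $\cov(\M)<\dd$ from a supercompact cardinal. Five arrows of the diagram might still have been equalities. Questions 42, 20 and 84 of~\cite{BBFM} ask, in this order, about the consistency of
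\begin{gather}
\bp<\add(\M), \qquad \cof(\M)<\dpp, \label{q1}\\
\bb<\non(\M), \label{q2}\\
\add(\M)<\bb, \qquad \dd<\cof(\M). \label{q3}
\end{gather}
The inequalities in~(\ref{q3}) are equivalent to $\cov(\M)<\bb$ and $\dd<\non(\M)$, respectively. The former is also posed as a problem in~\cite{Sh20}.

Later work has added a null ideal to the diagram~\cite{BGS21}, treated the case $2^{<\ka}>\ka$~\cite{Br22}, and separated localization cardinals of different widths~\cite{vdV24,BS25}. Khomskii, Koelbing, Laguzzi and Wohofsky~\cite{KKLW23} showed that the natural generalizations of Laver forcing add $\ka$-Cohen functions, which blocks the classical route to $\add(\M)<\bb$. To our knowledge, all five inequalities have remained open.

We prove that each of them is consistent. It follows that the diagram contains every provable inequality between two of its entries (Corollary~\ref{arrows}). The full analogue of the classical situation would be that every assignment of $\ka^+$ and $\ka^{++}$ permitted by the diagram is consistent. Here we fall short by one case out of twelve (Theorem~\ref{main} and Question~\ref{last}).

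As explained in~\cite{BBFM}, the difficulty is the lack of preservation theorems at limit stages of small cofinality. We get around it in three ways. For~(\ref{q1}), we iterate the forcing which adds a fast club and analyze the whole iteration at once. No large cardinal beyond the inaccessible $\ka$ is needed. One of the two models is then cut out by the submodel method of Goldstern, Kellner, Mej\'ia and Shelah~\cite{GKMS22}.

For~(\ref{q2}), we iterate products of an eventually different forcing and keep only some of the generics. The idea of passing to the subforcing generated by part of a larger iteration is Shelah's~\cite{Sh20}. We select the generics by reflecting a name for a normal measure, a device used for other purposes in~\cite{DS03,BFFM17}, and remove the other coordinates by an automorphism. This makes it possible to take ultrafilter limits of conditions, in the spirit of~\cite{Mi81,GMS16}. The argument also gives a short proof of the consistency of $\cov(\M)<\dd$ which does not need the theory of corrected iterations~\cite{Sh1126}. Unlike Shelah, we do not show that $\ka$ remains supercompact.

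For~(\ref{q3}), we give up $<\ka$-closure and use Radin forcing~\cite{Ra82}. The main lemma is a variation on Woodin's proof that $\diamondsuit_\ka$ can fail in a Radin extension (see~\cite{BN19}, and~\cite{BNZ2} for related guessing principles). The values of $\bb$ and $\dd$ come from Ben-Neria's description of the club filter in such extensions~\cite{BN19}.

Section 2 collects definitions and known facts. Section 3 contains the two constructions with supports of size $<\ka$, and Section 4 deals with Radin forcing. In Section 5 we put the models together and state what is left open.

\section{Preliminaries}

Throughout, $\ka$ is strongly inaccessible. The sets $[\sigma]=\{x\in2^\ka:\sigma\sub x\}$, for $\sigma\in2^{<\ka}$, generate the topology of $2^\ka$. A set is \emph{meager} if it is a union of $\ka$ many nowhere dense sets, and $\M$ is the ideal of meager sets. Its additivity, covering number, uniformity and cofinality are defined as usual. For $f,g\in\ka^\ka$, we write $f<^*g$ if $f(\al)<g(\al)$ for all large enough $\al<\ka$, and define $f\le^* g$ and $f\neq^*g$ in the same way. The least sizes of an unbounded and of a cofinal subset of $(\ka^\ka,\le^*)$ are $\bb$ and $\dd$.

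\begin{defi}
A \emph{partial slalom} is a function $\varphi$ whose domain is an unbounded subset of $\ka$ and which satisfies $\varphi(\al)\in[\ka]^{\le|\al|}$. It \emph{localizes} $f\in\ka^\ka$ if $f(\al)\in\varphi(\al)$ for all large enough $\al\in\dom(\varphi)$.
\begin{itemize}
\item $\bp$ is the least size of a family in $\ka^\ka$ which no single partial slalom localizes.
\item $\dpp$ is the least number of partial slaloms needed to localize all of $\ka^\ka$.
\end{itemize}
Allowing only slaloms with domain $\ka$ gives $\bt$ and $\dt$.
\end{defi}

\begin{figure}[ht]
\[
\setlength{\arraycolsep}{2pt}
\begin{array}{rcccl}
 & \non(\M) & \to & \cof(\M) & \to\dpp\to\dt\to2^\ka\\
 & \uparrow & & \uparrow & \\
 & \bb & \to & \dd & \\
 & \uparrow & & \uparrow & \\
\ka^+\to\bt\to\bp\to & \add(\M) & \to & \cov(\M) &
\end{array}
\]
\caption{The diagram of~\cite{BBFM}. An arrow stands for $\le$.}
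\label{diagram}
\end{figure}

\begin{fact}[{\cite[Section 3]{BBFM}}]\label{zfc}
The inequalities of Figure~\ref{diagram} hold. Moreover:
\begin{enumerate}
\item $\add(\M)=\min\{\bb,\cov(\M)\}$ and $\cof(\M)=\max\{\dd,\non(\M)\}$.
\item If for every $g\in\ka^\ka$ there is $f\in\mathcal F$ with $f\neq^*g$, then $\cov(\M)\le|\mathcal F|$.
\item If for every $\mathcal G\sub\ka^\ka$ of size $<\lambda$ there is $f$ with $f\neq^*g$ for all $g\in\mathcal G$, then $\non(\M)\ge\lambda$.
\end{enumerate}
\end{fact}

A \emph{filtration} of a set $S$ of size at most $\ka$ is a continuous, weakly increasing sequence $(S_\xi:\xi<\ka)$ of sets of size $<\ka$ with union $S$. An \emph{elementary chain} is a continuous increasing sequence $(N_\xi:\xi<\ka)$ of elementary submodels of some large $H(\chi)$ such that $|N_\xi|<\ka$, $N_\xi\cap\ka\in\ka$ and $N_\xi\in N_{\xi+1}$. Every member of $N_\xi$ of size $<\ka$ is then a subset of $N_\xi$, and every member of $N=\bigcup_\xi N_\xi$ of size $\le\ka$ is a subset of $N$. A filter $G$ on $\PP\in N_\xi$ is \emph{$N_\xi$-generic} if $G\cap N_\xi$ meets every dense subset of $\PP$ lying in $N_\xi$. In this case $G\cap N_\xi$ is directed.

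\begin{obs}\label{chain}
Let $\PP\in N$ be $<\ka$-closed and $\ka^+$-cc, and let $G$ be $\PP$-generic over $V$. In $V[G]$, the filter $G$ is $N_\xi$-generic for club many $\xi$.
\end{obs}

\begin{proof}
A dense set in $N$ contains a maximal antichain which is an element, and hence a subset, of $N$. So $G\cap N$ meets it. Now close off.
\end{proof}

\section{Iterations with support of size $<\ka$}

In both forcing notions of this section, a condition is a pair consisting of a \emph{stem} and a \emph{side condition}, and there are $\ka$ many stems. A condition $p$ of an iteration is a partial function whose domain $\supp(p)$ has size $<\ka$. We use only conditions whose stems are ground model objects, which is no loss (compare~\cite[Preliminary Lemma 56]{BBFM}). The \emph{trunk} of $p$ is the function assigning to each coordinate in $\supp(p)$ its stem. The following facts are standard for such iterations.
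\begin{itemize}
\item A directed set of size $<\ka$ has a lower bound, computed coordinatewise. So no sequences of ordinals of length $<\ka$ are added, and $\ka$ stays strongly inaccessible.
\item Fewer than $\ka$ conditions whose trunks agree on common coordinates have a lower bound whose trunk is the union of their trunks. By the $\Delta$-system lemma, the $\ka^+$-cc follows.
\item If $\cf(\ga)>\ka$, every subset of $\ka$ in $V[G_\ga]$ lies in $V[G_\be]$ for some $\be<\ga$.
\item A condition belongs to the generic filter if and only if each of its entries, when evaluated, belongs to the generic filter at that coordinate.
\end{itemize}

\subsection{Partial slaloms versus meager sets}

\begin{defi}
The \emph{fast club forcing} $\FF_\ka$ is given as follows:
\begin{itemize}
\item conditions are pairs $(a,C)$, where $a\sub\ka$ is closed and bounded and $C\sub\ka$ is club;
\item $(b,D)\le(a,C)$ if $b$ end-extends $a$, $b\sem a\sub C$ and $D\sub C$.
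\end{itemize}
\end{defi}

Let $\PP_\theta$ be the iteration of $\FF_\ka$ of length $\theta$ with supports of size $<\ka$, and write $p(\be)=(a^p_\be,\dot C^p_\be)$. The union $C_\be$ of the generic stems at $\be$ is a club. A pair $(a,C)$ is in the generic filter at $\be$ exactly when $C_\be$ end-extends $a$ and $C_\be\sem a\sub C$. In particular, $C_\be$ is almost contained in every club of $V[G_\be]$. Hence the function
\[ d_\be(\al)=\min(C_\be\sem(\al+1)) \]
dominates $\ka^\ka\cap V[G_\be]$. If $\be+\ka\le\theta$, the characteristic function $c_\be$ of $\{\xi<\ka:0\in C_{\be+\xi}\}$ is $\ka$-Cohen over $V[G_\be]$, because supports have size $<\ka$. Thus for regular $\theta>\ka$, Fact~\ref{zfc} gives $\add(\M)=\cof(\M)=\theta$ in the extension.

\begin{mainlem}\label{slalom}
Let $\dot\varphi$ be a $\PP_\theta$-name for a partial slalom, and let $\mathcal S$ be cofinal in $([\theta]^{\le\ka},\sub)$. Then there are functions $h_S\in\ka^\ka$, $S\in\mathcal S$, with the following property: if $f\in\ka^\ka$ and $h_S<^*f$ for all $S\in\mathcal S$, then $\PP_\theta$ forces that $\dot\varphi$ does not localize $f$.
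\end{mainlem}

\begin{proof}
For a trunk $t$, let $P_t$ be the set of conditions with trunk $t$. Say that $t$ \emph{allows} $\al$ if no member of $P_t$ forces $\al\notin\dom(\dot\varphi)$. Put
\[ X(t,\al)=\{\delta<\ka:\text{some } q\in P_t \text{ forces ``if }\al\in\dom(\dot\varphi)\text{ then }\delta\in\dot\varphi(\al)\text{''}\}. \]
If $t$ allows $\al$, then $|X(t,\al)|\le|\al|$. Otherwise the witnesses for $|\al|^+$ many elements would have a lower bound in $P_t$, and this lower bound would force $\al\notin\dom(\dot\varphi)$.

For $S\in\mathcal S$, fix a filtration $(S_\al:\al<\ka)$ of $S$. Let $T^S_\al$ be the set of trunks whose domain is contained in $S_\al$ and whose stems are contained in $\al+1$. As $\ka$ is strongly inaccessible, $|T^S_\al|<\ka$, and therefore
\[ h_S(\al)=\sup\bigcup\{X(t,\al):t\in T^S_\al\text{ and }t\text{ allows }\al\}<\ka . \]
Suppose that $p$ forces $f(\al)\in\dot\varphi(\al)$ for all $\al\in\dom(\dot\varphi)\sem\al_0$. We find $S\in\mathcal S$ such that $f(\al)\le h_S(\al)$ for cofinally many $\al$. This will prove the lemma.

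Take an elementary chain $(N_\xi:\xi<\ka)$, with union $N$, such that $N_0$ contains $p$, $\dot\varphi$, $\theta$ and the iteration. Choose $S\in\mathcal S$ with $N\cap\theta\sub S$. The set
\[ E=\{\xi<\ka:N_\xi\cap\ka=\xi\text{ and }N_\xi\cap\theta\sub S_\xi\} \]
is club. Let $G$ be generic with $p\in G$. By recursion on $\ga\in N\cap(\theta+1)$, let $E_\ga\in V[G_\ga]$ be the set of $\xi\in E$ such that
\begin{itemize}
\item[(a)] $\ga\in N_\xi$ and $G_\ga$ is $N_\xi$-generic,
\item[(b)] $C_\be\sem\xi\sub E_\be$ for all $\be\in N_\xi\cap\ga$.
\end{itemize}
Each $E_\ga$ contains a club of $V[G_\ga]$. For (a) this is Observation~\ref{chain}. For (b), note that by induction $C_\be$ is almost contained in $E_\be$ for each $\be\in N\cap\ga$, and close off.

For $\xi\in E_\ga$, clause (a) has two consequences.
\begin{itemize}
\item[(c)] $\xi\in C_\be$ for all $\be\in N_\xi\cap\ga$.
\item[(d)] If $\dot C\in N_\xi$ is a $\PP_\ga$-name for a club, then $\xi\in\dot C^G$, and every lower bound of $G_\ga\cap N_\xi$ forces $\dot C\cap(\xi+1)$ to be $\dot C^G\cap(\xi+1)$.
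\end{itemize}
Indeed, for each $\zeta<\xi$, some member of $G_\ga\cap N_\xi$ decides $\dot C\cap\zeta$ and $\min(\dot C\sem\zeta)$. The latter value lies in $N_\xi\cap\ka=\xi$. Since $\dot C$ is forced to be closed, (d) follows, and (c) is a special case.

Now fix any $\al\in\dom(\dot\varphi^G)$ above $\al_0$ and $\min E_\theta$. Let $\xi^-$ be the largest element of $E$ which is $\le\al$, and let $\xi^+$ be the next element of $E$. Put
\begin{gather*}
I=\{(\ga,\xi):\xi\in E_\ga\text{ and }\xi\le\al\},\\
R=\bigcup_{(\ga,\xi)\in I}(G_\ga\cap N_\xi),\qquad D=\bigcup_{(\ga,\xi)\in I}(N_\xi\cap\ga).
\end{gather*}
Define a trunk $t$ with domain $D$ by $t(\be)=C_\be\cap(\al+1)$. The sets $R$ and $D$ are contained in $N_{\xi^-}$, so $R$, $D$ and $t$ belong to $V$. Also $p\in R$, the supports of members of $R$ are contained in $D$, and $t\in T^S_\al$ because $D\sub S_{\xi^-}\sub S_\al$. For $\be\in D$ put $\eta_\be=\max t(\be)$. By (b) and (c),
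\begin{equation}\label{eta}
\begin{gathered}
\text{if }(\ga,\xi)\in I\text{ and }\be\in N_\xi\cap\ga,\text{ then}\\
\xi\le\eta_\be,\qquad(\be,\eta_\be)\in I,\qquad C_\be\sem(\al+1)\sub E_\be .
\end{gathered}
\end{equation}

We first show that $R$ has a lower bound $r\in P_t$. For $\be\in D$ let
\[ r(\be)=\Big(t(\be),\ \bigcap\{\dot C^q_\be:q\in R\text{ and }\be\in\supp(q)\}\Big). \]
We check by induction on $\be$ that $r\re\be\le q\re\be$ for all $q\in R$. Only the successor step needs an argument. Let $q\in G_\ga\cap N_\xi$ with $(\ga,\xi)\in I$, and let $\be\in\supp(q)$. Then $\be\in N_\xi\cap\ga$. By~(\ref{eta}), $\dot C^q_\be\in N_{\eta_\be}$ and $G_\be\cap N_{\eta_\be}\sub R$. The induction hypothesis and (d) show that $r\re\be$ decides $\dot C^q_\be\cap(\eta_\be+1)$ in the same way as $G$. Since $q\in G$ and $a^q_\be\sub\xi$, the set $t(\be)$ end-extends $a^q_\be$, and $t(\be)\sem a^q_\be\sub(\dot C^q_\be)^G$. Hence $r\re\be$ forces $r(\be)\le q(\be)$. This completes the induction. As $r\le p$, we obtain $f(\al)\in X(t,\al)$.

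Next we show that $t$ allows $\al$. Suppose some $q\in P_t$ forces $\al\notin\dom(\dot\varphi)$. The set of all trunks with domain contained in $N_{\xi^-}$ and stems contained in $\al+1$ belongs to $N_{\xi^+}$ and has size $<\ka$. So $t\in N_{\xi^+}$, and by elementarity we may take $q\in N_{\xi^+}$. Let $\be\in D$ and $\xi\in C_\be\sem(\al+1)$. By~(\ref{eta}), $\xi\in E_\be$, and in particular $\xi\ge\xi^+$. So $\dot C^q_\be\in N_\xi$, and (d) gives $\xi\in(\dot C^q_\be)^G$. Thus for every $\be\in\supp(q)$, the club $C_\be$ end-extends the stem of $q(\be)$ and obeys its side condition. This means that $q\in G$, contradicting $\al\in\dom(\dot\varphi^G)$.

We conclude that $f(\al)\le h_S(\al)$. Since $\al$ could be chosen arbitrarily large, we are done.
\end{proof}

\begin{thm}\label{partial}
Let $\ka$ be strongly inaccessible with $2^\ka=\ka^+$. Each of the following holds in a $<\ka$-closed $\ka^+$-cc extension.
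\begin{itemize}
\item[\rm(i)] $\ka^+=\cof(\M)<\dpp=2^\ka=\ka^{++}$.
\item[\rm(ii)] $\ka^+=\bp<\add(\M)=2^\ka=\ka^{++}$.
\end{itemize}
\end{thm}

\begin{proof}
(i) Force with $\PP_{\ka^{++}}$ to obtain a model $V_1$ of $\bb=2^\ka=\ka^{++}$. Then force with the iteration $\PP_{\ka^+}$ of $V_1$. In the final model $\cof(\M)=\ka^+$ and $2^\ka=\ka^{++}$. Given $\ka^+$ many names for partial slaloms, apply Main Lemma~\ref{slalom} in $V_1$ to each of them, with $\mathcal S$ the set of ordinals below $\ka^+$. This yields $\ka^+$ many functions, and some $f\in V_1$ dominates them all. None of the given slaloms localizes $f$. Hence $\dpp=\ka^{++}$.

(ii) Let $\mu=\ka^{+3}$ and $\theta=\ka^{++}$, and let $\PP=\PP_\mu*\dot\PP_\theta$. Write $d_i$, $i<\mu$, for the dominating functions added by the first factor. Write $d'_\be$ and $c'_\be$, $\be<\theta$, for the dominating and Cohen functions added by the second.

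In the extension by the first factor, $[\theta]^{\le\ka}$ has a cofinal subset of size $\theta$. Moreover, any $\theta$ many functions are dominated by $d_i$ for all large enough $i$. By Main Lemma~\ref{slalom} and the chain condition,
\begin{itemize}
\item[$(*)$] for every $\PP$-name $\dot\varphi$ for a partial slalom there is $i_0<\mu$ such that $\PP$ forces that $\dot\varphi$ localizes no $\dot d_i$ with $i\ge i_0$.
\end{itemize}

We now use the method of~\cite{GKMS22}. Choose $N\prec H(\chi)$ of size $\theta$ which contains $\PP$ and the above sequences of names, includes $\theta$, is closed under $\ka$-sequences, and satisfies $\cf(\sup(N\cap\mu))=\ka^+$. Since $\theta^\ka=\theta$, such an $N$ is obtained as the union of an $\in$-increasing chain of length $\ka^+$ of models with the other properties.

The suborder $\PP\cap N$ is $<\ka$-closed. Its antichains are antichains of $\PP$, so they have size $\le\ka$ and belong to $N$. By elementarity, $\PP\cap N$ is a complete suborder of $\PP$. For the same reason, the subsets of $\ka$ in $W=V[G\cap N]$ are exactly those which have a name in $N$. In particular $2^\ka\le\theta$ in $W$.

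The functions $d'_\be$ and $c'_\be$ belong to $W$. Every function in $W$ is dominated by $d'_\be$, and every meager set coded in $W$ omits $c'_\be$, for all large enough $\be<\theta$. So $\bb=\cov(\M)=\theta$ in $W$, and thus $\add(\M)=\theta$.

Finally, let $J$ be a cofinal subset of $N\cap\mu$ of size $\ka^+$. If $\dot\varphi\in N$, the ordinal $i_0$ in $(*)$ can be found in $N$. Hence no partial slalom in $W$ localizes all of $\{d_i:i\in J\}$, and $\bp=\ka^+$ in $W$.
\end{proof}

For $\ka=\omega$, the corresponding inequalities hold in the Hechler model and its dual~\cite{Br95}.

\subsection{Generalized eventually different forcing}

In this subsection, $\ka$ is supercompact and remains so after any $<\ka$-directed closed forcing. This can be arranged by Laver's theorem~\cite{La78}.

\begin{defi}
The forcing $\EE_\ka$ is given as follows:
\begin{itemize}
\item conditions are pairs $(s,F)$, where $s:2^{<\delta}\to2$ for some $\delta=\hgt(s)<\ka$, and $F\in[2^\ka]^{<\ka}$;
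\item $(s',F')\le(s,F)$ if $s'\supseteq s$, $F'\supseteq F$, and $s'(x\re\xi)=0$ whenever $x\in F$ and $\hgt(s)\le\xi<\hgt(s')$.
\end{itemize}
\end{defi}

Let $e:2^{<\ka}\to2$ be the union of the generic stems. By density, every node has arbitrarily long extensions on which $e$ takes the value $1$. Therefore
\[ B_e=\{x\in2^\ka:e(x\re\xi)=0\text{ for all large enough }\xi\} \]
is meager, and it contains all ground model elements of $2^\ka$. Let $c_e(\xi)=1$ if $e$ takes the value $1$ somewhere on $2^\xi$, and $c_e(\xi)=0$ otherwise. Then $c_e$ is $\ka$-Cohen over the ground model. To see this, extend the stem of a given $(s,F)$ by zeros to a height above $|F|$; from there on, any pattern can be realized.

Fix a regular $\theta>\ka$ and put $\Lambda=(\theta^\ka)^+$. Let $\PP=\PP_\Lambda$ be the iteration with supports of size $<\ka$ whose iterand at each stage is the $<\ka$-support product of $\ka^+$ copies of $\EE_\ka$. Its coordinates are the pairs $(\be,k)\in\Lambda\times\ka^+$, and we call $\be$ the \emph{level} of $(\be,k)$. We write $p(\be,k)=(s^p_{\be,k},\dot F^p_{\be,k})$, where $\dot F^p_{\be,k}$ is a $\PP_\be$-name. The restriction of $p$ to the levels below $\be$ is $p\re\be$, and the generic at $(\be,0)$ is $e_\be$. A directed subset of $\PP$ of size $<\ka$ has a greatest lower bound, obtained by taking unions of stems and of side conditions.

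Say that $p$ has \emph{width} $\nu$ if $p\re\be$ forces $|\dot F^p_{\be,k}|\le\nu$ for all $(\be,k)\in\supp(p)$. Conditions which have a width $\nu<\ka$ are dense: take the greatest lower bound of a decreasing $\omega$-sequence in which each term decides the sizes of the side conditions of the previous one.

Since $\PP$ is $<\ka$-directed closed, we can fix a $\PP$-name $\dot U$ for a normal measure on $\ka$.

\begin{lem}\label{reflect}
For unboundedly many $\be<\Lambda$ there is a $\PP_\be$-name $\dot U_\be$ such that $\PP$ forces $\dot U_\be=\dot U\cap V[\dot G_\be]$.
\end{lem}

\begin{proof}
For $\ga<\Lambda$ there are at most $\theta^\ka$ nice $\PP_\ga$-names $\dot X$ for subsets of $\ka$. For each, choose a maximal antichain deciding whether $\dot X\in\dot U$. It is contained in $\PP_{\ga'}$ for some $\ga'<\Lambda$. For club many $\be$, all antichains chosen for $\ga<\be$ lie in $\PP_\be$. Any such $\be$ of cofinality $>\ka$ is as required.
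\end{proof}

Let $u$ consist of the first $\theta$ ordinals given by Lemma~\ref{reflect}. Our model is
\[ W=V[(e_\be:\be\in u)]=V[G\cap\BB], \]
where $\BB$ is the complete subalgebra of the Boolean completion of $\PP$ generated by the values of the statements $\dot e_\be(\sigma)=1$, for $\be\in u$ and $\sigma\in2^{<\ka}$. By the $\ka^+$-cc, $|\BB|\le\theta^\ka$.

Any sequence $(\pi_\be:\be<\Lambda)$ of permutations of $\ka^+$ induces, by recursion on levels, an automorphism $\pi$ of $\PP$ which moves the coordinate $(\be,k)$ to $(\be,\pi_\be(k))$. It preserves stems and widths. If $\pi_\be(0)=0$ for all $\be\in u$, then $\pi$ fixes $\BB$ pointwise.

\begin{mainlem}\label{limit}
Let $p_\zeta\in\PP$, $\zeta<\ka$, have a common width $\nu<\ka$. Assume that their supports form a $\Delta$-system with root $\Delta$ and that their trunks agree on $\Delta$. Then there is no $\BB$-name $\dot\eta$ for an ordinal below $\ka$ such that $p_\zeta\forces\dot\eta\ge\zeta$ for all $\zeta<\ka$.
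\end{mainlem}

\begin{proof}
Suppose $\dot\eta$ is such a name. Take an elementary chain $(N_\zeta:\zeta<\ka)$, with union $N$, such that $N_0$ contains $\dot\eta$ and the iteration. As $|N|=\ka$, there is an automorphism $\pi$ as above which fixes $\BB$ pointwise and moves every coordinate in $\Delta\sem(u\times\{0\})$ out of $N$. The conditions $\pi(p_\zeta)$ satisfy the same assumptions as the $p_\zeta$. So we may assume that
\[ \Delta\cap N=v\times\{0\}\qquad\text{for some }v\sub u\text{ with }|v|<\ka . \]
For $\be\in v$, let $s_\be$ be the common stem of the $p_\zeta$ at $(\be,0)$. Choose $\PP_\be$-names $\dot x^\zeta_{\be,i}$, $i<\nu$, for elements of $2^\ka$ such that $p_\zeta\re\be$ forces $\dot F^{p_\zeta}_{\be,0}\sub\{\dot x^\zeta_{\be,i}:i<\nu\}$.

A coordinate outside $\Delta$ belongs to at most one of the supports. Hence there is a club $E$ such that every $\zeta\in E$ lies above the heights of the $s_\be$ and satisfies
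\begin{equation}\label{overlap}
N_\zeta\cap\ka=\zeta\qquad\text{and}\qquad\supp(p_\zeta)\cap N_\zeta=v\times\{0\}.
\end{equation}

Fix a well-ordering of $\PP$ in $V$. Given a generic $G$ and $\zeta\in E$, we attempt to define conditions $m^\zeta_\be\in\PP_\be$ by recursion on $\be\in v\cup\{\Lambda\}$. If all earlier ones are defined, $m^\zeta_\be$ is the least condition in $\PP_\be$, if there is one, such that
\begin{itemize}
\item[(a)] it extends $p_\zeta\re\be$, all members of $G_\be\cap N_\zeta$, and all $m^\zeta_\ga$ with $\ga\in v\cap\be$,
\item[(b)] if $\be\in v$, it decides $\dot x^\zeta_{\be,i}\re\zeta$ for each $i<\nu$, say as $\sigma^\zeta_{\be,i}\in2^\zeta$.
\end{itemize}
We do not require that $m^\zeta_\be\in G$. Let $Z_\be$ be the set of $\zeta\in E$ for which $m^\zeta_\be$ is defined. Up to and including stage $\be$, the construction uses only $G_\be$. So $Z_\be$ and the function $(\zeta,i)\mapsto\sigma^\zeta_{\be,i}$ belong to $V[G_\be]$.

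Let $\be\in v$ and $i<\nu$. If $Z_\be\in U$, normality gives a unique $y_{\be,i}\in2^\ka$ such that
\[ \{\zeta\in Z_\be:\sigma^\zeta_{\be,i}=y_{\be,i}\re\zeta\}\in U. \]
Otherwise let $y_{\be,i}$ be constantly $0$. In either case $y_{\be,i}$ is computed from $G_\be$ and $U\cap V[G_\be]$. Because $\be\in u$, it has a $\PP_\be$-name $\dot y_{\be,i}$. We may therefore define a condition $q$ with support $v\times\{0\}$ by
\[ q(\be,0)=(s_\be,\{\dot y_{\be,i}:i<\nu\}). \]

From now on assume $q\in G$. We claim that $Z_\be\in U$ for all $\be\in v\cup\{\Lambda\}$, and argue by induction on $\be$. By the induction hypothesis, $\ka$-completeness and Observation~\ref{chain}, the following hold for $U$-almost all $\zeta\in E$:
\begin{itemize}
\item $G$ is $N_\zeta$-generic,
\item $\zeta\in Z_\ga$ and $\sigma^\zeta_{\ga,i}=y_{\ga,i}\re\zeta$ for all $\ga\in v\cap\be$ and $i<\nu$.
\end{itemize}
Fix such a $\zeta$. It suffices to find a condition satisfying (a), since (b) can then be achieved by $<\ka$-closure.

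The directed set $G\cap N_\zeta$ belongs to $V$. Let $g$ be its greatest lower bound. Then $\supp(g)\sub N_\zeta$. By genericity, the stem of $g$ at $(\ga,0)$, for $\ga\in v$, is $e_\ga\re2^{<\zeta}$. By~(\ref{overlap}), these are the only coordinates which $g$ and $p_\zeta$ share. For $\ga\in v\cap\be$ we have $\ga\in N_\zeta$, so $r\re\ga\in G_\ga\cap N_\zeta$ for all $r\in G\cap N_\zeta$. It follows that $m^\zeta_\ga\le g\re\ga$. We look for a common extension in $\PP_\be$ of $g\re\be$, $p_\zeta\re\be$ and these $m^\zeta_\ga$.

Suppose first that $v\cap\be$ has no largest element, and let $\ga^*=\sup(v\cap\be)$. The greatest lower bound $m\in\PP_{\ga^*}$ of the decreasing sequence $(m^\zeta_\ga:\ga\in v\cap\be)$ extends both $g\re\ga^*$ and $p_\zeta\re\ga^*$. (If $v\cap\be$ is empty, $m$ is trivial.) On the levels in $[\ga^*,\be)$, the supports of $g$ and $p_\zeta$ are disjoint. Adding their entries on these levels to $m$ gives the desired condition.

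Now suppose that $\ga=\max(v\cap\be)$ exists. Since $q\in G$, the function $e_\ga$ extends $s_\ga$. For the same reason, for all $i<\nu$ and $\hgt(s_\ga)\le\xi<\zeta$,
\[ e_\ga(\sigma^\zeta_{\ga,i}\re\xi)=e_\ga(y_{\ga,i}\re\xi)=0 . \]
By (b), $m^\zeta_\ga$ therefore forces that
\[ \big(e_\ga\re2^{<\zeta},\ \dot F^g_{\ga,0}\cup\dot F^{p_\zeta}_{\ga,0}\big) \]
extends both $p_\zeta(\ga,0)$ and $g(\ga,0)$. Add this entry to $m^\zeta_\ga$. Every other coordinate with level in $[\ga,\be)$ lies in at most one of $\supp(g)$ and $\supp(p_\zeta)$, and we add the corresponding entries as well. This proves the claim.

Finally, some $r\in G\cap N$ decides $\dot\eta$, say as $\eta<\ka$. Choose $\zeta\in Z_\Lambda$ with $\zeta>\eta$ and $r\in N_\zeta$. Then $m^\zeta_\Lambda$ extends both $r$ and $p_\zeta$, which is absurd.
\end{proof}

\begin{thm}\label{ed}
Let $\ka$ be supercompact, indestructibly under $<\ka$-directed closed forcing. Let $\theta>\ka$ be regular, let $\mu=\bb$, and assume that $\lambda^{<\ka}<\mu$ for all $\lambda<\mu$. Then there is a $\ka^+$-cc extension, with no new sequences of ordinals of length $<\ka$, in which
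\[ \non(\M)=\cov(\M)=\theta,\qquad\bb\le\mu\le\dd,\qquad2^\ka=(\theta^\ka)^V . \]
\end{thm}

\begin{proof}
We use the model $W$. Since $W\sub V[G_{\sup u}]$ and $\cf(\sup u)=\theta$, any family of fewer than $\theta$ subsets of $\ka$ in $W$ is contained in $V[G_\be]$ for all large enough $\be\in u$. Hence the meager sets $B_{e_\be}$, $\be\in u$, show that $\cov(\M)\le\theta\le\non(\M)$ in $W$. The Cohen functions $c_{e_\be}$, $\be\in u$, show that $\non(\M)\le\theta\le\cov(\M)$. The value of $2^\ka$ follows from this and from $|\BB|\le\theta^\ka$.

In $V$, fix a $\le^*$-increasing unbounded sequence $(f_i:i<\mu)$. We show that it is unbounded in $W$, which gives $\bb\le\mu\le\dd$ there. Suppose some condition forces that the $\BB$-name $\dot g$ bounds it. For each $i<\mu$, choose $p_i\in\PP$ of some width $\nu_i<\ka$ and $\al_i<\ka$ such that
\[ p_i\forces f_i(\al)\le\dot g(\al)\text{ for all }\al\ge\al_i . \]
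There is $J\in[\mu]^\mu$ on which $\nu_i$ and $\al_i$ are constant, the supports of the $p_i$ form a $\Delta$-system, and their trunks agree on the root. The family $\{f_i:i\in J\}$ is unbounded in $V$. So for some $\al$ above the constant value of $\al_i$, the set $\{f_i(\al):i\in J\}$ is unbounded in $\ka$. Choose distinct $i_\zeta\in J$, $\zeta<\ka$, with $f_{i_\zeta}(\al)\ge\zeta$. The conditions $p_{i_\zeta}$ and the name $\dot g(\al)$ contradict Main Lemma~\ref{limit}.
\end{proof}

\begin{cor}\label{edcor}
Relative to a supercompact cardinal, each of the following is consistent with $\ka$ strongly inaccessible and $2^\ka=\ka^{++}$.
\begin{itemize}
\item[\rm(i)] $\bb=\ka^+$ and $\non(\M)=\cov(\M)=\ka^{++}$.
\item[\rm(ii)] {\rm(Shelah~\cite{Sh20})} $\non(\M)=\cov(\M)=\ka^+$ and $\dd=\ka^{++}$.
\end{itemize}
\end{cor}

\begin{proof}
Make $\ka$ indestructible, and then force $2^\ka=\ka^+$ by adding a Cohen subset of $\ka^+$. For (i), apply Theorem~\ref{ed} with $\theta=\ka^{++}$ and $\mu=\ka^+$. For (ii), first iterate $\FF_\ka$ for $\ka^{++}$ steps. This forcing is $<\ka$-directed closed and yields $\bb=2^\ka=\ka^{++}$. Then apply Theorem~\ref{ed} with $\theta=\ka^+$ and $\mu=\ka^{++}$.
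\end{proof}

\section{Radin forcing}

We recall what we need about Radin forcing from~\cite[Section 5]{Gi10} and~\cite[Section 2]{BNZ}. A \emph{measure sequence} has the form $w=\la\ka_w\ra\ha\la w(\tau):\tau<\ell(w)\ra$, where $\ka_w$ is inaccessible. If $\ell(w)>0$, we require an elementary embedding $j:V\to M$ with critical point $\ka_w$ such that
\[ w(\tau)=\{A\sub V_{\ka_w}:w\re\tau\in j(A)\}\qquad\text{for all }\tau<\ell(w). \]
Here $w\re\tau$ consists of $\ka_w$ and the first $\tau$ measures. As usual, we work in the largest class $\MS$ of measure sequences all of whose measures concentrate on $\MS$. Put $F(w)=\bigcap_{\tau<\ell(w)}w(\tau)$ if $\ell(w)>0$, and $F(w)=\{\emptyset\}$ otherwise.

Let $\ka$ be supercompact, and let $\lambda$ be regular with $\ka<\lambda\le2^\ka$. Then there is $U\in\MS$ with $\ka_U=\ka$ and $\ell(U)=\lambda$. We fix such a $U$ and an embedding $j:V\to M$ from which it is derived.

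\begin{defi}
\emph{Radin forcing} $\RR_U$ is given as follows:
\begin{itemize}
\item conditions are finite sequences $\la(w_0,A_0),\dots,(w_n,A_n)\ra$ such that $w_i\in\MS$, $w_n=U$, $A_i\in F(w_i)$, $A_i\sub\MS$, and, for $i<n$, $(w_i,A_i)\in V_{\ka_w}$ for all $w\in A_{i+1}\cup\{w_{i+1}\}$;
\item $q$ extends such a condition $p$ if each $w_i$ occurs in $q$ together with a subset of $A_i$, and every other pair $(w,B)$ of $q$ satisfies $w\in A_i$ and $B\sub A_i$, where $i$ is least with $\ka_w<\ka_{w_i}$.
\end{itemize}
The extension is \emph{direct} if there are no other pairs. The \emph{stem} of a condition is the sequence of its pairs without the last one.
\end{defi}

For a generic $G$, let $\MS_G$ be the set of measure sequences occurring in stems of members of $G$.

\begin{fact}\label{radinfact}\hfill
\begin{enumerate}
\item Conditions with the same stem are compatible. Hence $\RR_U$ is $\ka^+$-cc.
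\item If $A_s\in F(U)$ for every stem $s$, then the diagonal intersection
\[ \{w:w\in A_s\text{ for all stems }s\in V_{\ka_w}\} \]
belongs to $F(U)$.
\item Given a condition and a sentence of the forcing language, some direct extension of the condition decides the sentence.
\item Since $\cf(\lambda)>\ka$, the cardinal $\ka$ is strongly inaccessible in $V[G]$.
\item If $A\in F(U)$, then $A$ contains all $w\in\MS_G$ with $\ka_w$ large enough. If $A\in U(\tau)$ for some $\tau$, then $\{\ka_w:w\in A\cap\MS_G\}$ is unbounded in $\ka$.
\item {\rm(Ben-Neria~\cite{BN19}; see also~\cite[Section 2]{BNZ})} Since $\cf(\lambda)>\ka$, for every club $C\sub\ka$ in $V[G]$ there is $\Gamma\in V$ such that $\Gamma\in U(\tau)$ for all large enough $\tau<\lambda$, and $\ka_w\in C$ for all $w\in\Gamma\cap\MS_G$ with $\ka_w$ large enough.
\end{enumerate}
\end{fact}

\begin{lem}\label{scale}
In $V[G]$, $\bb=\dd=\lambda$.
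\end{lem}

\begin{proof}
We separate the measures as in~\cite[Section 2]{BNZ}. For each inaccessible $\al<\ka$, fix an injective enumeration $(x^\al_i:i<2^\al)$ of $\mathcal P(\al)$. Applying $j$ and evaluating at $\ka$ gives an injective enumeration $(X_\tau)$ of $\mathcal P(\ka)$ of length at least $\lambda$. For $\tau<\lambda$ put
\[ Y_\tau=\{w\in\MS\cap V_\ka:\ell(w)<2^{\ka_w}\text{ and }x^{\ka_w}_{\ell(w)}=X_\tau\cap\ka_w\}. \]
For $\rho<\lambda$ we have $Y_\tau\in U(\rho)$ if and only if $X_\rho=X_\tau$, that is, if and only if $\rho=\tau$. In $V[G]$ define
\[ d_\tau(\al)=\min\{\ka_w:w\in Y_\tau\cap\MS_G\text{ and }\ka_w>\al\}. \]
Let $g\in\ka^\ka\cap V[G]$, and apply Fact~\ref{radinfact}(6) to the club of closure points of $g$. For all large enough $\tau$ we have $\Gamma\in U(\tau)$, so $\Gamma\cup(V_\ka\sem Y_\tau)\in F(U)$. For such $\tau$, Fact~\ref{radinfact}(5) shows that $d_\tau(\al)$ is a closure point of $g$ for all large $\al$.

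Thus every $g$ satisfies $g<^*d_\tau$ for all large enough $\tau<\lambda$. As $\lambda$ is still regular, $\lambda\le\bb\le\dd\le\lambda$.
\end{proof}

Let $L=\{\al:\la\al\ra\in\MS_G\}$ be the set of generic points coming from sequences of length $0$. These sequences form a set in $U(0)$, so $L$ is unbounded in $\ka$. The next lemma says that, when read along $L$, the ground model subsets of $\ka$ behave like a Sierpi\'nski set.

\begin{mainlem}\label{sierpinski}
Let $g\in V[G]$ be a function with domain $L$. There are at most $\ka$ many $X\in\mathcal P(\ka)\cap V$ such that $g(\al)=X\cap\al$ for cofinally many $\al\in L$.
\end{mainlem}

\begin{proof}
Let $\dot g$ be a name for $g$, extended to all of $\ka$. Say that a stem \emph{ends at $\al$} if its last pair is $(\la\al\ra,\emptyset)$. There are at most $\al$ such stems, because their other pairs lie in $V_\al$. In $V$, let $\Phi(\al)$ be the set of $x\sub\al$ such that $\dot g(\al)=\check x$ is forced by some condition whose stem ends at $\al$. By Fact~\ref{radinfact}(1), each stem contributes at most one $x$. So $|\Phi(\al)|\le\al$, and $j(\Phi)(\ka)$ has size at most $\ka$.

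Fix $X\sub\ka$ in $V$ with $X\notin j(\Phi)(\ka)$. We show that $\dot g(\al)\neq X\cap\al$ is forced for all large enough $\al\in\dot L$. The set
\[ B=\{w\in\MS\cap V_\ka:\ell(w)>0\text{ or }X\cap\ka_w\notin\Phi(\ka_w)\} \]
belongs to $U(0)$ by the choice of $X$, and to all other $U(\tau)$ by its first clause.

Let $s$ be a stem ending at some $\al$ with $\la\al\ra\in B$. By Fact~\ref{radinfact}(3), there is a condition $s^*\ha\la(U,A_s)\ra$ deciding whether $\dot g(\al)=X\cap\al$, where $s^*$ arises from $s$ by shrinking the sets in its pairs. Since $s^*$ also ends at $\al$ and $X\cap\al\notin\Phi(\al)$, the decision is negative. Let $B^*\in F(U)$ be the intersection of $B$ with the diagonal intersection of these sets $A_s$.

The conditions $p$ whose last set is contained in $B^*$ are dense. Fix such a $p$. Let $q\le p$, and suppose that $\la\al\ra$ occurs in $q$ above the stem of $p$. Then $\la\al\ra\in B$. Write
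\[ q=s\ha t\ha\la(U,A)\ra, \]
where $s$ ends at $\al$. Consider any measure sequence $w$ which occurs in $t$, belongs to a set occurring in $t$, or belongs to $A$. It lies in $B^*$ and satisfies $s\in V_{\ka_w}$, so $w\in A_s$. Hence $s^*\ha t\ha\la(U,A)\ra$ extends both $q$ and $s^*\ha\la(U,A_s)\ra$, and it forces $\dot g(\al)\neq X\cap\al$. Therefore $p$ forces this inequality for every $\al\in\dot L$ above its stem.
\end{proof}

\begin{thm}\label{radin}
Let $\ka$ be supercompact and let $\lambda$ be regular with $\ka<\lambda\le2^\ka$. There is a $\ka^+$-cc extension, with the same value of $2^\ka$, in which $\ka$ is strongly inaccessible and
\[ \add(\M)=\cov(\M)=\ka^+,\qquad\bb=\dd=\lambda,\qquad\non(\M)=\cof(\M)=2^\ka . \]
\end{thm}

\begin{proof}
Force with $\RR_U$. It is $\ka^+$-cc and has size $2^\ka$, so $2^\ka$ does not change. Lemma~\ref{scale} gives the values of $\bb$ and $\dd$.

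For $X\in\mathcal P(\ka)\cap V$, define $f_X$ on $L$ by $f_X(\al)=X\cap\al$. Identifying $L$ with $\ka$ by its increasing enumeration, and $(V_\ka)^V$ with $\ka$ by a bijection, we regard $f_X$ as an element of $\ka^\ka$. By Main Lemma~\ref{sierpinski}, each $g\in\ka^\ka$ satisfies $f_X\neq^*g$ for all but $\ka$ many $X$.

So any $\ka^+$ many of the $f_X$ form a family as in Fact~\ref{zfc}(2), and $\cov(\M)=\ka^+$. Also, given fewer than $2^\ka$ functions $g$, some $X$ satisfies $f_X\neq^*g$ for all of them. By Fact~\ref{zfc}(3), $\non(\M)=2^\ka$.
\end{proof}

After Laver's preparation, we can force $2^\ka=\ka^{++}$ while keeping $\ka$ supercompact. The two choices of $\lambda$ then give the inequalities in~(\ref{q3}).

\begin{cor}\label{radincor}
Relative to a supercompact cardinal, each of the following is consistent with $\ka$ strongly inaccessible and $2^\ka=\ka^{++}$.
\begin{itemize}
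\item[\rm(i)] $\dd=\ka^+$ and $\non(\M)=\ka^{++}$.
\item[\rm(ii)] $\cov(\M)=\ka^+$ and $\bb=\ka^{++}$.
\end{itemize}
\end{cor}

\section{Completeness of the diagram}

Assume $2^\ka=\ka^{++}$. Call an assignment of $\ka^+$ and $\ka^{++}$ to the ten invariants \emph{admissible} if it respects Figure~\ref{diagram} and the equations in Fact~\ref{zfc}(1). There are three admissible assignments with $\cof(\M)=\ka^+$ and three with $\add(\M)=\ka^{++}$. In the remaining ones $\add(\M)<\cof(\M)$, and there are six possibilities for the four middle cardinals. Table~\ref{table} lists all twelve.

\begin{table}[ht]
\begin{center}
\footnotesize
\setlength{\tabcolsep}{3pt}
\begin{tabular}{r|cccccccccc|l}
 & $\bt$ & $\bp$ & $\add$ & $\bb$ & $\cov$ & $\non$ & $\dd$ & $\cof$ & $\dpp$ & $\dt$ & model\\
\hline
1 & 1&1&1&1&1&1&1&1&1&1 & \cite[Prop.~52(ii)]{BBFM}\\
2 & 1&1&1&1&1&1&1&1&1&2 & \cite[Thm.~60(ii)]{BBFM}\\
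3 & 1&1&1&1&1&1&1&1&2&2 & Thm.~\ref{partial}(i)\\
4 & 1&1&1&1&1&2&1&2&2&2 & Cor.~\ref{radincor}(i)\\
5 & 1&1&1&1&1&1&2&2&2&2 & \cite{Sh20}, Cor.~\ref{edcor}(ii)\\
6 & 1&1&1&1&1&2&2&2&2&2 & open\\
7 & 1&1&1&1&2&1&2&2&2&2 & \cite[Prop.~47]{BBFM}\\
8 & 1&1&1&1&2&2&2&2&2&2 & Cor.~\ref{edcor}(i)\\
9 & 1&1&1&2&1&2&2&2&2&2 & Cor.~\ref{radincor}(ii)\\
10 & 1&1&2&2&2&2&2&2&2&2 & Thm.~\ref{partial}(ii)\\
11 & 1&2&2&2&2&2&2&2&2&2 & \cite[Thm.~60(i)]{BBFM}\\
12 & 2&2&2&2&2&2&2&2&2&2 & \cite[Prop.~52(i)]{BBFM}
\end{tabular}
\end{center}
\caption{The admissible assignments. The entries $1$ and $2$ stand for $\ka^+$ and $\ka^{++}$. The columns $\add$, $\cov$, $\non$ and $\cof$ refer to $\M$.}
\label{table}
\end{table}

\begin{thm}\label{main}
Relative to a supercompact cardinal, every admissible assignment, with the possible exception of row~$6$, is consistent with $\ka$ strongly inaccessible and $2^\ka=\ka^{++}$.
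\end{thm}

\begin{proof}
The results cited from~\cite{BBFM}, applied with $\lambda=\ka^{++}$, give models of $2^\ka=\ka^{++}$ in which, respectively,
\begin{itemize}
\item $\dt=\ka^+$ (row 1),
\item $\dpp<\dt$ (row 2),
\item $\non(\M)<\cov(\M)$ (row 7),
\item $\bt<\bp$ (row 11),
\item $\bt=\ka^{++}$ (row 12).
\end{itemize}
The other six models were constructed above. In each case, the values stated determine the whole row by Fact~\ref{zfc}.
\end{proof}

\begin{cor}\label{arrows}
Let $\mathfrak x$ and $\mathfrak y$ be entries of Figure~\ref{diagram} such that no path of arrows leads from $\mathfrak x$ to $\mathfrak y$. Relative to a supercompact cardinal, it is consistent that $\ka$ is strongly inaccessible and $\mathfrak y<\mathfrak x$.
\end{cor}

\begin{proof}
Here we count the trivial path, so $\mathfrak x$ and $\mathfrak y$ are different entries and $\mathfrak x$ is not $\ka^+$. If $\mathfrak x$ is one of
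\[ 2^\ka,\ \ \dt,\ \ \dpp,\ \ \non(\M),\ \ \dd,\ \ \cov(\M),\ \ \bb,\ \ \add(\M),\ \ \bp,\ \ \bt, \]
use row $1$, $2$, $3$, $4$, $5$, $7$, $9$, $10$, $11$ or $12$, respectively. In that row, the entries with value $\ka^{++}$ are exactly those reachable from $\mathfrak x$. If $\mathfrak x$ is $\cof(\M)$, use row $5$ when $\mathfrak y$ is $\non(\M)$, and row $4$ otherwise.
\end{proof}

Our methods do not reach row 6. In the models of Section 3 we have $\non(\M)\le\cov(\M)$, because Cohen functions are added cofinally often, and in those of Section 4 we have $\bb=\dd$.

\begin{ques}\label{last}
Is it consistent that $\ka$ is strongly inaccessible and
\[ \max\{\bb,\cov(\M)\}<\min\{\dd,\non(\M)\}\,? \]
\end{ques}

We also do not know whether the large cardinals in Corollaries~\ref{edcor} and~\ref{radincor} are necessary. For row 5, this was already asked in~\cite{Sh20}.

\begin{ques}
Can rows $4$, $5$, $8$ and $9$ be forced starting from just a strongly inaccessible cardinal?
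\end{ques}

\end{document}
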